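# Constant mean curvature balls with spherical boundary in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Espinar, and independently Maximo and Nunes, have recently proved that an immersed disc of constant mean curvature in $\mathbb R^3$ bounded by a circle is flat or a spherical cap. We show that the corresponding statement for hypersurfaces is false in almost every dimension. For all $n$ in a set of natural density one, and all sufficiently small $H>0$, the unit sphere $\mathbb S^{n-1}\subset\mathbb R^{n+1}$ bounds an immersed $n$-ball with constant mean curvature $H$ which is not totally umbilical. These balls lie on one side of the hyperplane of their boundary and are transverse to it.

## 1. Introduction

The spherical cap problem asks which compact hypersurfaces of constant mean curvature in $\mathbb R^{n+1}$ are bounded by a round $(n-1)$-sphere. Flat balls and spherical caps are the evident solutions. Kapouleas [Ka] found immersed surfaces of higher genus bounded by a circle, so uniqueness needs a further hypothesis. Two have been proposed: that the hypersurface is embedded, or that it has the topology of a ball (see [BEMR, L1], and [ALM] for the problem in arbitrary dimension).

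For embedded hypersurfaces the main tool is Alexandrov reflection. Koiso [Ko] obtained uniqueness when the hypersurface avoids the exterior of its boundary in the boundary hyperplane. Brito, Sá Earp, Meeks and Rosenberg [BEMR] obtained it when the hypersurface is transverse to that hyperplane along the boundary. For the higher order mean curvatures $H_r$, $r\ge2$, transversality follows from ellipticity. In this way Alías and Malacarne [AM], and Alías, de Lira and Malacarne [ALM], solved the embedded problem for those curvatures. Convex hypersurfaces are treated by Cruz and Nelli [CN].

The topological version goes back to a question of Gulliver and Kusner of 1984. For surfaces, after partial results such as [ALP], it was answered affirmatively by Espinar [E] and by Maximo and Nunes [MN]. López [L2] extended their theorem to the other three-dimensional space forms. These proofs are two-dimensional. Here we prove that the conclusion itself depends on the dimension (Theorem 7.2):

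*There is a set $\mathcal D\subset\mathbb N$ of natural density one with the following property. For every $n\in\mathcal D$ and every sufficiently small $H>0$, there is a smooth immersion of the closed $n$-ball into $\mathbb R^{n+1}$, with constant mean curvature $H$ and not totally umbilical, which maps the boundary diffeomorphically onto the unit sphere of a hyperplane $\Pi$. Its interior lies in an open half-space determined by $\Pi$, and it is transverse to $\Pi$ along the boundary.*

Thus the topology of a ball cannot replace embeddedness in the theorems of [Ko] and [BEMR]. To our knowledge these are the first non-umbilical immersed balls of constant mean curvature with spherical boundary in Euclidean space. The argument is asymptotic in $n$. It does not exhibit a particular element of $\mathcal D$, and it leaves open the case $n=3$.

The examples come from closed hypersurfaces. Hsiang, Teng and Yu [HTY] and Hsiang [H] discovered non-round immersed spheres of constant mean curvature, invariant under a product of orthogonal groups. We remove a small ball from such a sphere and deform the rest until its boundary is round. This step uses weighted estimates of the kind familiar from [MP], together with the flux formula.

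The real difficulty is that the hole breaks the symmetry, so we must control the Jacobi fields which are not invariant. We do so by letting $n\to\infty$. In suitable variables the generating curve converges to a sign-changing radial solution of
$$\Delta w+w\log w^2=0\quad\text{in }\mathbb R^2,$$
the stationary equation of [BM]. The zero of $w$ corresponds to a small loop of the curve. Section 3 studies the limit equation, and Section 4 constructs a sphere with one loop. In Section 5 we show that a Jacobi field of angular degree $l\ge2$ cannot change sign along the generating curve. In Section 6 we show that if it does not change sign, then
$$l=\gamma n-c\log n+C+o(1),\qquad c>0.$$
Since $l$ is an integer, this can happen only for a set of dimensions of density zero. Section 7 makes the hole.

## 2. Preliminaries

We write $n=m+2$ and $\mathbb R^{n+1}=\mathbb R^{m+1}\times\mathbb R^2$. We denote by $\mathcal H=nH$ the sum of the principal curvatures, with the sign for which it is positive on a sphere with its outward normal.

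Let $(x(s),y(s))$ be a curve in the open quadrant, with $x'=-\sin\varphi$ and $y'=\cos\varphi$. It generates the hypersurface $(x\omega,y\theta)$, $\omega\in\mathbb S^m$, $\theta\in\mathbb S^1$, with unit normal $\mathbf N=(\cos\varphi\,\omega,\sin\varphi\,\theta)$. The principal curvatures are $\varphi'$, $\cos\varphi/x$ ($m$ times) and $\sin\varphi/y$. The equation $\mathcal H=m$ is therefore
$$\varphi'=m-\frac{m\cos\varphi}{x}-\frac{\sin\varphi}{y}.\tag{2.1}$$
In particular $\varphi$ crosses odd multiples of $\pi$ only transversally and upwards. Moreover
$$F=x^m\Big(\cos\varphi-\frac{m}{m+1}x\Big)\quad\text{satisfies}\quad F'=\frac{x^m\sin^2\varphi}{y}\ge0.\tag{2.2}$$
From each point of either open half-axis there issues a unique solution generating a smooth hypersurface. It is a radial graph, and it depends analytically on the point.

Let $L=\Delta+|A|^2$ be the Jacobi operator. On the product of $f(s)$ with a spherical harmonic of degree $l$ in $\omega$, it acts as
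$$L_\Lambda f=\frac{(x^my f')'}{x^my}+|A|^2f-\frac{\Lambda}{x^2}f,\qquad \Lambda=l(l+m-1).$$
The components of $\mathbf N$ are Jacobi fields, so
$$L_\Lambda\cos\varphi=-\frac{\Lambda-m}{x^2}\cos\varphi,\qquad L_\Lambda\sin\varphi=-\Big(\frac{\Lambda}{x^2}-\frac1{y^2}\Big)\sin\varphi.\tag{2.3}$$

## 3. A logarithmic equation

For $a\ge2$, let $w$ solve
$$w''+\frac{w'}r+w\log w^2=0,\qquad w(0)=e^{a/2},\quad w'(0)=0.\tag{3.1}$$
The nonlinearity satisfies Osgood's condition. Hence solutions are unique, depend continuously on $a$, and have simple zeros. For $a=2$ the solution is $e^{1-r^2/2}$.

Put $\Phi(t)=t\log t-t$ and $E=w'^2+\Phi(w^2)$. Then
$$E'=-2w'^2/r,\qquad (r^2E)'=2r\,\Phi(w^2).\tag{3.2}$$
In particular $w^2\le e^a$. Where $w\neq0$, set $p=-w'/w$ and $\sigma=p-r$. Direct computation gives
$$(\sigma'+\sigma/r)'=2p\sigma',\qquad \Theta:=rw^2\sigma'=rE+ww',\qquad \Theta'=\frac{w^2\sigma}{r}=-w^2-\frac{ww'}r.\tag{3.3}$$
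Let $j_0=2.404\ldots$ and $j_1=3.831\ldots$ be the first positive zeros of the Bessel functions $J_0$ and $J_1$.

**Lemma 3.1.** *If $a>2$, then $w$ has a first zero $r_0$, and*
$$\frac{j_0}{\sqrt a}\le r_0\le\frac{j_0}{\sqrt{a-2}},\qquad \log w^2\le a\Big(1-\frac{r^2}2\Big)\ \text{ on }[0,r_0).$$

*Proof.* We have $\sigma(0)=0$ and $\sigma'(0)=a/2-1>0$. By (3.3), $\sigma$ and $\sigma'$ stay positive as long as $w>0$, and then
$$\sigma'+\sigma/r\ge a-2+\sigma^2.$$
This gives $p\ge ar/2$, and hence the last inequality. It also says that $z=e^{r^2/2}w$ satisfies $z''+z'/r+(a-2)z\le0$. Sturm comparison gives the upper bound for $r_0$. The lower bound follows in the same way from $\log w^2\le a$. ∎

Let $I_1$ be the set of $a>2$ for which $E$ becomes negative before $w$ has a second zero. Let $I_2$ be the set for which $w$ has a second zero. These sets are open, and they are disjoint because $E>0$ at a zero of $w$. Let $I_0$ be the rest of $(2,\infty)$.

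**Lemma 3.2.** *All $a$ close to $2$ lie in $I_1$, and $[3.8,\infty)\subset I_2$. If $a\in I_0$, then $w$ and $w'$ decay exponentially, $r_0^2>3/2$, and on $(r_0,\infty)$*
$$p<r,\qquad \log w^2<\tfrac32-(r-r_1)^2,$$
*where $r_1>1.96$ is the only critical point of $w$ in that interval.*

*Proof.* Let $a\in I_0$, so that $E>0$ everywhere. At a critical point we have $w^2>e$, so the point is a strict local maximum of $|w|$. Hence $w$ is eventually monotone. Its limit is $0$, because a limit $-1$ would give $E\to-1$. It follows that $w$ has exactly one critical point $r_1>r_0$.

Since $p^2>1-\log w^2$, the function $w$ decays exponentially. So does $w'$, by $(rw')'=-rw\log w^2$. Thus $\Theta\to0$ at infinity.

On $(r_0,r_1]$ we have $\sigma<0$. If $\sigma$ vanished later, (3.3) would make $\Theta$ positive and increasing from there on, which is impossible. So $\sigma<0$ on $(r_0,\infty)$. There $\Theta$ decreases to $0$, and therefore $p'>1$. Writing $w(r_1)^2=e^b$, we get
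$$\log w^2\le b-(r-r_1)^2\qquad (r>r_0).$$
By (3.3),
$$r_1e^b(b-1)=\Theta(r_1)\le\int_{r_1}^\infty w^2\,dr\le\frac{\sqrt\pi}2e^b.$$
Comparison of Prüfer angles with $J_0(\sqrt a\,r)$ gives $r_1\ge j_1/\sqrt a$. Hence $b\le1+0.24\sqrt a$.

Next we estimate $r_0^2w'(r_0)^2=r_0\Theta(r_0)$ in two ways. By (3.3) and an integration by parts,
$$r_0^2w'(r_0)^2=r_0\int_{r_0}^\infty w^2\Big(1+\frac1{2r^2}\Big)dr\le\sqrt\pi\,e^b\Big(r_0+\frac1{2r_0}\Big).$$
On the other hand, (3.1) gives $w\ge e^{a/2}(1-ar^2/4)$ on $[0,2/\sqrt a]$. Also $\Phi\ge-1$, and $\Phi(t)\ge\Phi(t')-1$ for $t\ge t'\ge0$. So (3.2) gives
$$r_0^2w'(r_0)^2\ge\frac4a\int_0^1\Phi(e^at^2)\,dt-r_0^2=\frac{4(3a-5)}{9a}e^a-r_0^2.$$
If $a\ge3.8$, these estimates and Lemma 3.1 imply
$$0.74\,e^a\le3.3+\sqrt\pi\,e^{1+0.24\sqrt a}\,(1.8+0.21\sqrt a).$$
At $a=3.8$ the left side exceeds $33$ and the right side is less than $21$. The quotient of the right side by the left is decreasing. Hence $a<3.8$, and the stated bounds for $r_0$, $r_1$ and $\log w^2$ follow.

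As $a\to\infty$, $e^{-a/2}w(r/\sqrt a)$ converges to $J_0(r)$, so large $a$ lie in $I_2$. By connectedness, $[3.8,\infty)\subset I_2$.

Finally let $a\downarrow2$. Then $r_0\to\infty$. By Lemma 3.1 and dominated convergence,
$$r_0^2E(r_0)\to\int_0^\infty2r\,\Phi(e^{2-r^2})\,dr=0.$$
Suppose $a\notin I_1$, and let $r_2\le\infty$ be the second zero of $w$. Then $|w|$ exceeds $1$ somewhere in $(r_0,r_2)$, where $w'^2\le E(r_0)+1$. By (3.3),
$$r_0E(r_0)\ge\int_{r_0}^{r_2}w^2\,dr\ge\frac1{3\sqrt{E(r_0)+1}}.$$
This is impossible for $a$ close to $2$. ∎

**Lemma 3.3.** *Some $a_*\in I_0$ belongs to the closures of both $I_1$ and $I_2$.*

*Proof.* By connectedness it suffices to show that the compact set $I_0$ is finite. For this we show that, near each of its points $a_0$, it is the zero set of an analytic function.

For $a\in I_0$, use $t=-\log w^2\in[t_0,\infty)$ as variable on the tail, with $t_0$ large. Put $\vartheta=E/w^2=p^2-t-1$. By (3.2),
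$$\vartheta(t)=\int_t^\infty e^{t-t'}\frac{p(t')}{r(t')}\,dt',\qquad p=\sqrt{t+1+\vartheta},\qquad r(t)=r(t_0)+\int_{t_0}^t\frac{dt'}{2p}.\tag{3.4}$$
Since $p<r$, we have $0<\vartheta<1$ and $r(t_0)>\sqrt{t_0}$.

Let $r(t_0)$ vary in the complex unit disc about its value for $a_0$. For large $t_0$, the right side of (3.4) maps the set of continuous complex functions with $\sup|\vartheta|\le2$ into itself, with Lipschitz constant $O(1/t_0)$. So (3.4) determines $\vartheta(t_0)$ as an analytic function of $r(t_0)$. A value $a$ near $a_0$ lies in $I_0$ exactly when its Cauchy data at the level $t_0$ satisfy this relation.

Those data are analytic in $a$. To see this across $r_0$, use $w$ as the independent variable: the system for $(r,w')$ is then continuous in $w$ and analytic in the unknowns. ∎

We fix such an $a_*$ for the rest of the paper.

## 4. An immersed sphere with one loop

Let $c_{m,a}$ be the solution of (2.1) starting at $(e^{a/m},0)$ with $\varphi=0$. Put $k=\sqrt{m/2}$. Introduce the parameter $r$ by $dr=k\,ds/x$, $r(0)=0$, and the unknowns
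$$\eta=ky,\qquad w_m=x^{m/2}\cos\frac\varphi2,\qquad v_m=-2k\,x^{m/2}\sin\frac\varphi2.$$
The half angle is suggested by the spinor representation of surfaces. We have
$$x^m=w_m^2+\frac{v_m^2}{2m},\qquad k\sin\varphi=-\frac{v_mw_m}{x^m},\qquad 1-\cos\varphi=\frac{2v_m^2}{2mw_m^2+v_m^2},\tag{4.1}$$
and (2.1) becomes
$$\frac{dw_m}{dr}=v_m\Big(\frac{1+x}2-\frac{x\sin\varphi}{4k\eta}\Big),\quad \frac{dv_m}{dr}=-m(x-1)w_m-\frac{x\,v_m}{\eta}\cos^2\frac\varphi2,\quad\frac{d\eta}{dr}=x\cos\varphi.\tag{4.2}$$

**Lemma 4.1.** *Let $m\to\infty$, and let the initial parameters converge to $a$. Then $(w_m,v_m,\eta)\to(w,w',r)$ locally uniformly on $[0,\infty)$, and smoothly away from the zeros of $w$. Moreover $w_m\to w$ in $C^1_{loc}$, and $mF\to-E$ where $w\ne0$.*

*Proof.* Near $r=0$, regard $U=m\log x$ as a radial function of $\eta\theta\in\mathbb R^2$. The equation $\mathcal H=m$ reads
$$\tfrac12\operatorname{div}\frac{x\nabla U}{W}+m\Big(1-\frac1{xW}\Big)=0,\qquad W^2=1+\frac{x^2|\nabla U|^2}{2m}.$$
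It depends smoothly on $1/m$, and at $1/m=0$ it is (3.1) for $e^{U/2}$. This proves the claim near $r=0$.

Further on, the right sides of (4.2) are bounded as long as $\eta$ and $|(w_m,v_m)|$ stay in a compact subset of $(0,\infty)$. Under that condition $x\to1$, and $m(x-1)w_m-w_m\log w_m^2\to0$ uniformly.

A subsequential limit $(w,v)$ thus has $w'=v$, so its zeros are isolated. Off these zeros $\cos\varphi\to1$. By dominated convergence the limit solves (3.1), with $\eta=r$. Uniqueness for (3.1) allows us to continue over any bounded interval. The other assertions follow from (4.1) and (4.2). ∎

We say that a solution of (2.1) is of *type 1* if $F$ becomes positive before $\varphi$ reaches $3\pi$. It is of *type 2* if $\varphi$ reaches $3\pi$, and of *type 0* otherwise. Types 1 and 2 are open conditions. They exclude each other, because $F>0$ persists by (2.2) and forces $\cos\varphi>0$.

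**Lemma 4.2.** *Let $m$ be large. Suppose that a solution of type 0 satisfies*
$$x<1,\qquad y>1/k,\qquad 2\pi<\varphi<5\pi/2\tag{4.3}$$
*at some point. Then (4.3) persists until the curve reaches the axis $x=0$, where the hypersurface closes smoothly. Along this final arc*
$$0<x-\cos\varphi\le\frac{k+1}{m+1}.\tag{4.4}$$

*Proof.* While (4.3) holds, $x$ decreases and $y$ increases. The value $\varphi=2\pi$ cannot be reached, since it would give $F>0$.

Suppose that $\varphi$ reaches $5\pi/2$ with $x>0$. As long as $\varphi\le3\pi$ and $y\ge1/(2k)$, we then have $\varphi'\ge m-2k\ge m/2$. This lasts for a length at most $\pi/m$, during which $y$ stays above $1/(2k)$. Also
$$(x^m\cos\varphi)'=-x^m\sin\varphi\,(m-\sin\varphi/y)\le0,$$
so $x^m\cos\varphi$ is negative and decreasing, and $x$ stays away from $0$. Hence $\varphi$ reaches $3\pi$, a contradiction.

So (4.3) persists, and $F\le0$ gives $0<\cos\varphi<x$. The curve therefore reaches $x=0$ in finite length, orthogonally and with bounded curvature. The hypersurface is $C^{1,1}$ there, hence smooth by elliptic regularity. Integrating (2.2) from the axis gives $-F\le kx^{m+1}/(m+1)$, and (4.4) follows. ∎

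From now on $w$ is the solution of (3.1) for $a_*$. Fix $R>r_1$ with $w(R)^2<1$. By Lemma 4.1, (4.3) holds at $r=R$ for all $a$ near $a_*$ and all large $m$.

**Proposition 4.3.** *For large $m$ there are parameters $a_m\to a_*$ with the following properties.*

1. *The curve $c_{m,a_m}$ is of type 0. It generates an immersion $M_m$ of $\mathbb S^n$ with $\mathcal H=m$.*
2. *$M_m$ belongs to a smooth family $M_{m,a}$ of $O(m+1)\times O(2)$-invariant immersed spheres, defined for $a$ near $a_m$. Their generating curves begin as $c_{m,a}$, and*
$$\mathcal H=m+\mu(a)\chi_1.$$
*Here $\chi_1\ge0$ is an invariant function supported in the final arc, and $\mu$ has an isolated zero at $a_m$, where it changes sign.*
3. *If $f$ is a smooth invariant function on $M_m$ with $f(0)=0$ and $Lf=\mu_1\chi_1$, $\mu_1\in\mathbb R$, then $f=0$ and $\mu_1=0$.*

*Proof.* Take $a'\in I_1$ and $a''\in I_2$ close to $a_*$. By Lemma 4.1, for large $m$ the corresponding curves are of types 1 and 2. The parameters of type 0 between them form a nonempty compact set. By Lemma 4.2, each of their curves joins the two axes and generates an immersion of the standard sphere.

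Fix one of these curves, ending at $(0,b_0)$. Let $y=y_b(x)$ be the solution issuing from $(0,b)$. Choose $x_1>0$ so small that $\partial_by_b>0$ on $[0,x_1]$, for $b$ in a fixed neighbourhood of $b_0$.

The Cauchy data of the $y_b$ at $x=x_1$ form an analytic arc $\mathcal C$. It divides a small disc of Cauchy data into two parts. By Lemma 4.2, the data of type 0 in this disc are exactly those on $\mathcal C$. So each of the two parts consists of data of a single type.

The data of $c_{m,a}$ at $x_1$ are analytic in $a$. Hence the parameters of type 0 are locally the zeros of an analytic function, and there are finitely many between $a'$ and $a''$. We choose as $a_m$ one at which the type changes. The data of $c_{m,a}$ then cross $\mathcal C$ at $a_m$. Letting $a'$ and $a''$ tend slowly to $a_*$, we get $a_m\to a_*$.

Let $\chi_1(x)\ge0$ be a nonzero bump function supported in the part $x_1/2<x<x_1$ of the final arc. Let $y_{b,\mu}$ be the graph issuing from $(0,b)$ with $\mathcal H=m+\mu\chi_1$. At $\mu=0$, the Wronskian of $\partial_by$ and $\partial_\mu y$ at $x_1$ is, up to sign, the integral of $\chi_1\partial_by$ against a positive weight. So it does not vanish.

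Thus $(b,\mu)$ are local coordinates for the Cauchy data, in which $\mathcal C=\{\mu=0\}$. Matching with $c_{m,a}$ proves (2). In (3), $f$ vanishes up to $x_1$ by uniqueness of the solution regular at $s=0$. The nonvanishing of the same Wronskian finishes the proof. ∎

The generating curve of $M_m$ has exactly one point $s_0$ with $\varphi=\pi$, and $r(s_0)\to r_0$. This is the centre of its loop.

## 5. Jacobi fields which change sign

**Proposition 5.1.** *Let $m$ be large and $l\ge2$. Suppose that the product of $f(s)\not\equiv0$ with a spherical harmonic of degree $l$ is a Jacobi field on $M_m$. Then $f$ has no zero in the interior of the generating curve.*

*Proof.* We have $\Lambda\ge2m+2$. We shall construct a continuous, piecewise smooth function $B$, positive in the interior except at $s_0$. It will satisfy $L_{2m+2}B<0$ on its smooth pieces, and its derivative will jump only downwards away from $s_0$.

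Let $\mathcal S=\partial_r^2+r^{-1}\partial_r+\log w^2-2$. By Lemma 4.1, for a fixed smooth radial function $u$,
$$k^{-2}L_{2m+2}\big(u/|w|\big)\longrightarrow \mathcal Su/|w|\tag{5.1}$$
uniformly on compact subsets of $[0,\infty)\setminus\{r_0\}$.

Let $S$ be the $C^1$ function equal to $(3/2+r^2)^{-1}$ for $r^2\le3/2$, and to a multiple of $1/r$ for $r^2\ge3/2$. We claim that $\mathcal SS<0$ on both closed pieces, away from $r_0$.

- For $t=r^2\le3/2$, Lemmas 3.1 and 3.2 give $\log w^2<4-2t$. Hence
$$\frac{\mathcal SS}{S}<\frac{4t-6}{(3/2+t)^2}+2-2t=-\frac{2(t-1/2)^2(t+3)}{(3/2+t)^2}\le0.$$
- For $r^2\ge3/2$ we have $\mathcal SS/S=r^{-2}+\log w^2-2$. If $r<r_0$, then $\log w^2<1$. If $r_0<r\le\sqrt2$, then $\log w^2<5/4$ by Lemma 3.2. In the remaining case, $r^{-2}\le1/2$ and $\log w^2<3/2$.

This proves the claim.

Near $r_0$ we replace $S/|w|$ by $k|\sin\varphi|$. Off $r_0$ this function converges to $|w'|/|w|$. By (2.3) it is a strict supersolution away from $s_0$, since $4>r_0^{-2}$.

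Near $r_0$, the quotient $|w'|/S$ is a multiple of $r|w'|$, whose derivative is $rw\log w^2$. So the quotient has a strict local minimum at $r_0$. We may therefore choose $\kappa>0$ and points $r_-<r_-'<r_0<r_+'<r_+$ near $r_0$ such that $|w'|>\kappa S$ at $r_\pm$ and $|w'|<\kappa S$ at $r'_\pm$.

On the final arc we use $\cos\varphi$, which is a positive strict supersolution by (2.3). Since $S/|w|\to\infty$, there are $\kappa'>0$ and $R'>R$ such that $\kappa S/|w|$ is smaller than $\kappa'$ at $R$ and larger than $\kappa'$ at $R'$. Now set
$$B=\begin{cases}\kappa S/|w|&\text{on }[0,r_-]\cup[r_+,R],\\ \min\{\kappa S/|w|,\ k|\sin\varphi|\}&\text{on }[r_-,r_-']\cup[r_+',r_+],\\ k|\sin\varphi|&\text{on }[r_-',r_+'],\\ \min\{\kappa S/|w|,\ \kappa'\cos\varphi\}&\text{on }[R,R'],\\ \kappa'\cos\varphi&\text{for }r\ge R'.\end{cases}$$
By (5.1) and Lemma 4.1, $B$ has the required properties for large $m$.

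Suppose that $f$ has an interior zero. Then it has a nodal interval $J$ which does not contain $s_0$ in its interior. We may assume $f>0$ on $J$. Since $L_\Lambda B$ is a negative measure on $J$,
$$0>\int_Jf\,(L_\Lambda B)\,x^my\,ds=\big[x^my\,(fB'-Bf')\big]_{\partial J}.$$
An endpoint on an axis contributes zero to the right side. An endpoint where $f=0$ contributes a nonnegative amount. This is a contradiction. ∎

## 6. Jacobi fields concentrated on the loop

**Proposition 6.1.** *There are constants $\gamma,c>0$ and $C$ such that, if $M_m$ has a Jacobi field as in Proposition 5.1, then*
$$l=\gamma m-c\log m+C+o(1)\qquad(m\to\infty).$$

*Proof.* By Proposition 5.1 we may assume $f>0$. Let $d\tau=m\,ds/x$, with $\tau(s_0)=0$. Put $\alpha=1/m$ and $\zeta=x/(my)$. Denoting $\tau$-derivatives by dots,
$$\dot\varphi=x-\cos\varphi-\zeta\sin\varphi,\qquad \dot x=-\alpha x\sin\varphi,\qquad\dot\zeta=-\alpha\zeta\sin\varphi-\zeta^2\cos\varphi.\tag{6.1}$$
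The initial values are $\varphi=\pi$, $x=1+\beta$ and $\zeta=\delta$. By (4.1), $x(s_0)^m=(w'(r_0)^2+o(1))/(2m)$. Hence, for a constant $C_1$,
$$\beta=\frac{-\log m+C_1+o(1)}m,\qquad\delta^2=\frac{1+o(1)}{2mr_0^2}.\tag{6.2}$$
With $\lambda=\Lambda/m^2$, the Jacobi equation is
$$\ddot f+D\dot f+Qf=\lambda f,\tag{6.3}$$
where
$$D=-(1-\alpha)\sin\varphi+\zeta\cos\varphi,\qquad Q=\dot\varphi^2+\alpha\cos^2\varphi+\zeta^2\sin^2\varphi.$$
It is symmetric for the measure $d\nu=x^{m-1}y\,d\tau$. Its Liouville normal form is $\ddot g+Vg=\lambda g$, with $V=Q-\dot D/2-D^2/4$. Let $T=\log^2m$, and let $\lambda_T$ be the largest Dirichlet eigenvalue on $[-T,T]$.

*Step 1: the expansion of $\lambda_T$.* We regard $\mathbf p=(\alpha,\beta,\delta)$ as a free parameter in (6.1). For $\mathbf p=0$,
$$\varphi=\pi+2\arctan\tau,\qquad V=V_0=\frac3{(1+\tau^2)^2}.$$
The equation $\ddot g+V_0g=0$ has the solution $\tau/\sqrt{1+\tau^2}$, with one zero. So $\partial_\tau^2+V_0$ has exactly one positive eigenvalue $\lambda_0$ on the line. Its normalized eigenfunction $g_0$ decays exponentially.

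For $|\mathbf p|=O(m^{-1/2})$ and $|\tau|\le T$, the derivatives of $V$ in $\mathbf p$ up to order three are bounded by a fixed polynomial in $|\tau|$. Indeed, at $\mathbf p=0$ the variational system of (6.1) is triangular. Its only nonzero diagonal entry is $\sin\varphi=-2\tau/(1+\tau^2)$, so its propagator grows polynomially. Since $|\mathbf p|T^N\to0$ for every $N$, a continuity argument extends this bound to the whole range. Variation of constants then bounds the derivatives.

On $[-T,T]$ the top eigenvalue for $\mathbf p=0$ is separated from the rest of the spectrum, uniformly in $T$. So second order perturbation theory applies, with a remainder $O(m^{-3/2}T^N)$ for some $N$. Its coefficients converge as $T\to\infty$, and those of orders zero and one converge exponentially fast.

The symmetry $(\tau,\varphi,\zeta)\mapsto(-\tau,2\pi-\varphi,-\zeta)$ shows that $\lambda_T$ is even in $\delta$. For the values (6.2), therefore,
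$$\lambda_T=\lambda_0+c_1\alpha+c_2\beta+c_3\delta^2+o(1/m),\qquad c_2=\int_{\mathbb R}\partial_\beta V\,g_0^2\,d\tau.\tag{6.4}$$

To find the sign of $c_2$, take $\alpha=\delta=0$. Then $x=1+\beta$ and
$$V=(x-\cos\varphi)^2+\tfrac12\cos\varphi\,(x-\cos\varphi)-\tfrac14\sin^2\varphi.$$
At $\beta=0$ we have $\partial_\beta\varphi=\frac12(\tau+\tau^3/3)\dot\varphi$. With $u=1+\tau^2$, this gives
$$\partial_\beta V=\frac12+\frac3u+\frac12\Big(\tau+\frac{\tau^3}3\Big)\dot V_0=\frac12+\frac{u^2-2u+4}{u^3}>0.$$
Hence $c_2>0$.

*Step 2: $\lambda=\lambda_T+o(1/m)$.* Since $f>0$, we have $\lambda\ge\lambda_T$.

Along the whole curve $\zeta\sin\varphi\to0$ uniformly. For $r\le R$ we have $x\to1$ and $\tau=\sqrt{2m}\,(r-r(s_0))$. As $w_m\to w$ in $C^1$, (4.1) gives $1-\cos\varphi=O(\tau^{-2})$ there. For $r\ge R$ we have (4.4). So there is $T_0$, independent of $m$, such that $Q\le\lambda_0/2$ for $|\tau|\ge T_0$ and $m$ large.

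Let $h$ be a Lipschitz function which is constant near both ends of the curve. Multiplying (6.3) by $h^2f$ gives
$$\int\Big(\big|\partial_\tau(hf)\big|^2+(\lambda-Q)h^2f^2\Big)d\nu=\int\dot h^2f^2\,d\nu.\tag{6.5}$$
First take $h=0$ for $|\tau|\le T_0$, and $h=e^{\kappa\min\{|\tau|,T\}}$ for $|\tau|\ge T_0+1$, with $\kappa=\sqrt{\lambda_0}/2$. This yields
$$\int_{|\tau|\ge T-1}f^2d\nu=O(e^{-2\kappa T})\int f^2d\nu.$$
Then take for $h$ a cutoff supported in $[-T,T]$ and equal to $1$ on $[1-T,T-1]$. Using $hf$ as a test function for $\lambda_T$, we get $\lambda_T\ge\lambda-O(e^{-2\kappa T})$. This completes Step 2.

By (6.2) and (6.4), for a constant $C_2$,
$$\frac{l(l+m-1)}{m^2}=\lambda_0+\frac{-c_2\log m+C_2+o(1)}m.$$
Solving for $l$ proves the proposition, with $\gamma(\gamma+1)=\lambda_0$ and $c=c_2/(2\gamma+1)$. ∎

**Corollary 6.2.** *For all $m$ outside a set of natural density zero, $M_m$ has no nonzero $O(2)$-invariant Jacobi field of degree $l\ge2$ in $\omega$.*

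*Proof.* Fix $\epsilon>0$. By Proposition 6.1, for all large exceptional $m$ the number $\gamma m-c\log m+C$ is within $\epsilon$ of an integer. We check that the $m$ with this property have upper density $O(\epsilon)$.

If $\gamma$ is irrational, divide the integers into blocks of a large fixed length. The oscillation of $\log m$ on a block tends to zero, so the claim follows from the equidistribution of $\gamma m$.

If $\gamma$ is rational with denominator $d$, then $d(c\log m-C)$ is within $d\epsilon$ of an integer. Since $c\ne0$, this confines $m$ to intervals of relative length $O(\epsilon)$ around the terms of a geometric progression.

Letting $\epsilon\to0$ finishes the proof. ∎

## 7. Balls with spherical boundary

Fix a large $m$ as in Corollary 6.2, and write $M_a=M_{m,a}$. Let $e_1$ be a unit vector of $\mathbb R^{m+1}$, and put $N_1=\langle\mathbf N,e_1\rangle$. Let $o=(e^{a/m}e_1,0)\in M_a$, and let $G=O(m)\times O(2)$ be its stabilizer. All functions in this section are $G$-invariant.

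Near $o$, $M_a$ is a graph $z=g_a(\xi)$ in the direction $e_1$ over its tangent hyperplane. The principal curvatures at $o$ are $e^{-a/m}$ ($m$ times) and $m(1-e^{-a/m})/2$ (twice). Their mean is $\bar\kappa=m/n$. With $\varrho=|\xi|$,
$$g_a=-\tfrac12\varrho^2(\bar\kappa+Y)+O(\varrho^3),$$
where $Y$ is a spherical harmonic of degree two with minimum $e^{-a/m}-\bar\kappa$.

For $a=a_m$ and $m\to\infty$ we have $(n+2)\min Y\to2-a_*>-2$. So we may assume, for $a$ near $a_m$, that
$$\bar\kappa+\tfrac{n+2}2\,Y>0.\tag{7.1}$$
By Lemmas 4.1 and 4.2 we may also assume that the height $z$ attains its maximum on $M_a$ only at $o$.

We parametrize the $M_a$ equivariantly by a fixed sphere $\mathbb S^n$, with the coordinates $\xi$ near $o$. We extend $\varrho$ to a positive function away from $o$, and put $\Omega_\varepsilon=\{\varrho\ge\varepsilon\}$. For small $\varepsilon$, this is the complement of a coordinate ball in $\mathbb S^n$, hence diffeomorphic to the closed $n$-ball.

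Let $X$ be an equivariant vector field along $M_a$ with $\langle X,\mathbf N\rangle>0$. We take it equal to $e_1$ near $o$, and to $\mathbf N$ outside a small neighbourhood of $o$. Let $\mathcal H_a(u)$ be the value of $\mathcal H$ after displacement by $uX$. Its linearization at $u=0$ is $\mathcal L_au=-L(\langle X,\mathbf N\rangle u)$.

Let $\chi_2\ge0$ be a nonzero bump function supported near $-o$, where $N_1<0$. We call $u$ *normalized* if it vanishes at $-o$ and on the orbit $\{y=0,\ \omega\perp e_1\}$.

Let $\|u\|_{j,\beta}$ be the usual weighted $C^{j,1/2}$ norm. It is the supremum, over the dyadic annuli $\varrho\sim\rho$ of $\Omega_\varepsilon$, of $\rho^\beta$ times the scale invariant Hölder norm on the annulus.

**Lemma 7.1.** *For $a$ near $a_m$ and small $\varepsilon$, the problem*
$$\mathcal L_au-\mu_1\chi_1-\mu_2\chi_2=f\ \text{ in }\Omega_\varepsilon,\qquad u=\psi\ \text{ on }\partial\Omega_\varepsilon,\qquad u\text{ normalized},$$
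*has a unique solution $(u,\mu_1,\mu_2)$. With $C$ independent of $a$ and $\varepsilon$,*
$$\|u\|_{2,1/2}+|\mu_1|+|\mu_2|\le C\big(\|f\|_{0,5/2}+\varepsilon^{1/2}\|\psi(\varepsilon\,\cdot)\|_{C^{2,1/2}}\big).$$

*Proof.* The problem has index zero, so it suffices to prove the estimate.

First we show that the homogeneous problem on the closed sphere $M_{a_m}$ has only the trivial solution. Integration against $N_1$ gives $\mu_2=0$, because $\int\chi_1N_1=0$ by symmetry. Expand $\langle X,\mathbf N\rangle u$ in spherical harmonics of $\omega$. The components of degree $l\ge2$ vanish by Corollary 6.2. The component of degree one is regular at $s=0$, so it is a multiple of $N_1$. The normalization shows that this multiple is zero, and that the invariant component vanishes at $s=0$. Proposition 4.3(3) now gives $u=0$ and $\mu_1=0$.

Suppose that the estimate fails along sequences $a\to a_m$ and $\varepsilon\to0$. By the Schauder estimates we may assume that $\sup\varrho^{1/2}|u|+|\mu_1|+|\mu_2|=1$, while the data tend to zero.

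Away from $o$, a subsequence converges to a solution of the homogeneous problem which is $O(\varrho^{-1/2})$. As $n\ge3$, its singularity is removable, so this limit is trivial. Hence $\mu_1,\mu_2\to0$, and the supremum is attained at points tending to $o$.

Rescaling at those points gives a nonzero harmonic function bounded by $|\xi|^{-1/2}$. It is defined either on $\mathbb R^n\setminus\{0\}$, or outside a ball with zero boundary values. Both cases are impossible. ∎

**Theorem 7.2.** *There is a set $\mathcal D\subset\mathbb N$ of natural density one with the following property. For every $n\in\mathcal D$ there is $H_0>0$ such that, for each $H\in(0,H_0)$, there is a smooth immersion of the closed $n$-ball into $\mathbb R^{n+1}$ with constant mean curvature $H$ for which:*

1. *the boundary is mapped diffeomorphically onto the unit sphere of a hyperplane $\Pi$;*
2. *the immersion is not totally umbilical;*
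3. *the interior lies in an open half-space determined by $\Pi$, and the immersion is transverse to $\Pi$ along the boundary.*

*Proof.* Let $\mathcal D$ consist of the integers $n=m+2$ with $m$ as above. Fix a small interval $[a_-,a_+]$ around $a_m$ on which Lemma 7.1 holds, with $\mu(a_-)\mu(a_+)<0$. For $(a,t)\in[a_-,a_+]\times[-1,1]$ we solve
$$\mathcal H_a(u)=m+(\mu(a)+\mu_1)\chi_1+\mu_2\chi_2\ \text{ in }\Omega_\varepsilon,\qquad g_a+u=\varepsilon^2(t-\bar\kappa/2)\ \text{ on }\partial\Omega_\varepsilon,\tag{7.2}$$
with $u$ normalized. The boundary of the displaced hypersurface is a round sphere of radius $\varepsilon$ in a hyperplane $\Pi$ orthogonal to $e_1$.

The boundary data contribute $O(\varepsilon^{5/2})$ in Lemma 7.1. On a ball $\|u\|_{2,1/2}\le K\varepsilon^{5/2}$ we have $u=O(\varepsilon^2)$ and $\nabla u=O(\varepsilon)$. Since $\mathcal H_a$ is quasilinear, its nonlinear remainder has Lipschitz constant $O(\varepsilon)$ on this ball, from $\|\cdot\|_{2,1/2}$ to $\|\cdot\|_{0,5/2}$.

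For a fixed large $K$ and all small $\varepsilon$, the contraction principle therefore gives a solution of (7.2). It is continuous in $(a,t)$, and $\mu_1,\mu_2=O(\varepsilon^{5/2})$. It defines a smooth immersion $M$ of $\Omega_\varepsilon$.

As $\varepsilon\to0$, any limit of $\varepsilon^{-2}u(\varepsilon\xi)$ is harmonic on $\varrho>1$, tends to zero at infinity, and equals $t+Y/2$ on $\varrho=1$. Thus
$$\varepsilon^{-2}u(\varepsilon\xi)\longrightarrow t\varrho^{2-n}+\tfrac12Y\varrho^{-n}\tag{7.3}$$
in $C^2$ on bounded subsets of $\{\varrho\ge1\}$, uniformly in $(a,t)$.

We now apply the flux formula. On $M$ we have $\Delta z=-\mathcal HN_1$. Also $\int_MN_1=-|B_\varepsilon|$, where $B_\varepsilon$ is the flat ball spanning $\partial M$. Hence
$$\Psi:=\int_M(\mathcal H-m)N_1=\oint_{\varrho=\varepsilon}\frac{\partial_\varrho(g_a+u)}{\sqrt{1+|\nabla(g_a+u)|^2}}+m|B_\varepsilon|.$$
The leading contribution of $g_a$ cancels $m|B_\varepsilon|$. By (7.3),
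$$\varepsilon^{-n}\Psi\longrightarrow-(n-2)\,|\mathbb S^{n-1}|\,t\tag{7.4}$$
uniformly in $(a,t)$.

So for small $\varepsilon$, $\Psi$ has opposite signs on the sides $t=\pm1$ of the rectangle. Likewise $\mu(a)+\mu_1$ has opposite signs on the sides $a=a_\pm$. By the Poincaré–Miranda theorem both functions vanish at some point. There $\mu_2\int_M\chi_2N_1=\Psi=0$, so $\mu_2=0$ and $\mathcal H\equiv m$.

After a dilation by $1/\varepsilon$, the boundary is a unit sphere and the mean curvature is $H=m\varepsilon/n$. Since every small $\varepsilon$ is allowed, every small $H$ occurs. This proves (1). Away from $o$, before the dilation, $M$ is $C^2$-close to $M_a$, which is not umbilical at $-o$. This proves (2).

For (3), note that (7.4) forces $t\to0$ at the chosen points. By (7.3), the height of $M$ over $\Pi$ at $\varepsilon\xi$, divided by $\varepsilon^2$, differs by $o(1)$ in $C^1$ on bounded sets from
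$$-\tfrac12\big[\bar\kappa(\varrho^2-1)+Y(\varrho^2-\varrho^{-n})\big].$$
For $\varrho\ge1$ we have $0\le\varrho^2-\varrho^{-n}\le\frac{n+2}2(\varrho^2-1)$. By (7.1), the displayed function is negative for $\varrho>1$ and has negative radial derivative at $\varrho=1$.

This proves transversality, and one-sidedness on $\varepsilon<\varrho\le K'\varepsilon$ for any fixed $K'$. On the rest of $\Omega_\varepsilon$, the height of $M_a$ relative to $o$ is at most $-c'\varrho^2$ for some $c'>0$. Both $u$ and the height of $\Pi$ are $O(\varepsilon^2)$. Taking $K'$ large finishes the proof. ∎
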